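\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}

\title{The trace formula in Banach spaces close to Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex Banach space and let $d_n(X)$ be the supremum of
the distances of its $n$-dimensional subspaces from Hilbert space. We
show that if $d_n(X)=O(\log^*n)$, where $\log^*$ is the iterated
logarithm, then the trace of a nuclear operator on $X$ is determined by
its eigenvalues, and equals their sum whenever that sum converges. On
the other hand, for every $\epsilon>0$ there is a space with
$d_n(X)=O((\log^*n)^{1+\epsilon})$ which fails even the approximation
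property. This answers two questions arising from the work of Johnson
and Szankowski.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Banach space. An element $u=\sum x_i^*\otimes x_i$
of the projective tensor product $X^*\hat\otimes X$ has a trace
$\tr u=\sum x_i^*(x_i)$, and it induces the nuclear operator
$T_ux=\sum x_i^*(x)x_i$. Grothendieck \cite{G} showed that $X$ has the
approximation property if and only if $T_u=0$ implies $\tr u=0$. In that
case one may speak of the trace of a nuclear operator. We call $X$ a
\emph{Lidskii space} if
\begin{equation}\label{trace}
\tr u=\sum_{n=1}^\infty\lambda_n(T_u)
\end{equation}
whenever the eigenvalues $\lambda_n(T_u)$ are absolutely summable. That
Hilbert space has this property is the classical trace theorem
(\cite{L}, cf.\ \cite{G}). The summability has to be assumed, since it
is automatic only in spaces isomorphic to Hilbert space \cite{JKMR}.

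Every subspace of a Lidskii space has the approximation property. In
view of the counterexamples of Enflo \cite{E}, Davie \cite{D} and
Szankowski \cite{S}, such a space must therefore be rather close to
Hilbert space. The first non-Hilbertian spaces all of whose subspaces
have the approximation property were found by Johnson \cite{J}. Pisier
\cite{P2} then proved that weak Hilbert spaces are Lidskii spaces.
Johnson and Szankowski \cite{JS2} extended his argument to the
$\Gamma$-\emph{spaces}, which are defined by
$\liminf G_n(X)^{1/n}<\infty$, where
\[
G_n(X)=\sup\{|\det(x_i^*(x_j))_{i,j\le n}|:\
\|x_i^*\|\le1,\ \|x_j\|\le1\}.
\]

The usual measure of closeness to Hilbert space is the growth of
\[
d_n(X)=\sup\{d(E,\ell_2^{\dim E}):\ E\subset X,\ \dim E\le n\},
\]
where $d$ is the Banach--Mazur distance. In \cite{JS1} Johnson and
Szankowski showed that $X$ has the approximation property if $d_n(X)$
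tends to infinity slowly enough, their rate being obtained by inverting
an iterated exponential. Two questions arise from this work (cf.\ the
problems in \cite{JS1} and \cite{JS2}). Does sufficiently slow growth of
$d_n(X)$ also imply the trace formula? And does a much more generous
condition, such as $d_n(X)=o(\log n)$, already imply the approximation
property? To our knowledge both have remained open.

We shall answer the first question positively and the second negatively,
and locate the critical rate of growth. Put $\tau_0=1$ and
$\tau_{k+1}=2^{\tau_k}$, and let $\log^*n$ be the least $k$ with
$n\le\tau_k$. Then the condition
\begin{equation}\label{rate}
d_n(X)=O\big(\log^*n\,(\log\log^*n)^\alpha\big)
\end{equation}
implies \eqref{trace} if $\alpha\le1$, while for $\alpha>1$ it does not
imply the approximation property (Theorem \ref{final}). When
$\alpha\le1$ we recover the trace of \emph{every} nuclear operator from
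its eigenvalues, by a fixed summation method. We also obtain a Lidskii
space with a symmetric basis which is not a $\Gamma$-space. We do not
decide whether the approximation property for all subspaces implies
\eqref{trace} in general.

The idea behind the positive result comes from Kalton's work on sums of
commutators \cite{K}. He considers the sum of those eigenvalues which lie
outside a disk, and adds a radial term to make the function being summed
subharmonic. Averaging over the boundary of an analytic disk of operators
then shows that the truncated sum is almost additive. In \cite{K} the
boundary values are normal operators. In a Banach space we use operators
of finite rank instead. The resulting estimate involves only one scale of
the spectrum, and a perturbation of small operator norm does not enter
it, whatever its nuclear norm. This is what allows $d_n(X)$ to be
unbounded.

The scale is selected by a martingale argument. Here the passage through
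a tower of dimensions follows \cite{LT} and \cite{JS1}, and the single
step is modelled on the weak regularity lemma of Frieze and Kannan
\cite{FK}. The counterexample uses Enflo's scheme of telescoping
normalized traces.

\section{The key estimates}

Let $T$ be a compact operator on $X$. We list its nonzero eigenvalues
$\lambda_n=\lambda_n(T)$ by decreasing modulus, with their algebraic
multiplicities, and complete a finite list with zeros. If
$f:\mathbb C\to\mathbb C$ vanishes near the origin we write
$\hat f(T)=\sum f(\lambda_n)$. As in \cite{K}, we use the functionals
\[
\nu(T)=\sum_{|\lambda_n|\ge1}1,\qquad
\mu(T)=\sum_{n}\log_+|\lambda_n|,\qquad
\chi(T)=\sum_{|\lambda_n|\ge1}\lambda_n.
\]
The part of the subharmonic function of \cite[Lemma 2.6]{K} will be
played by
\[
h(\lambda)=
\begin{cases}
0,&|\lambda|\le1,\\
2\log|\lambda|+\Re(\lambda-\lambda^{-1}),&|\lambda|\ge1.
\end{cases}
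\]

\begin{lemma}\label{sub}
The function $h$ is subharmonic, and in fact
\begin{equation}\label{riesz}
h(\lambda)=\Re\lambda+
\int_0^{2\pi}\log|1-\lambda e^{i\theta}|\,(1+\cos\theta)
\frac{d\theta}{\pi}.
\end{equation}
For every compact $T$ we have $\Re\chi(T)\le\hat h(T)+\nu(T)$.
\end{lemma}

\begin{proof}
If $|\lambda|\le1$ then
$\log|1-\lambda e^{i\theta}|=-\Re\sum_{j\ge1}\lambda^je^{ij\theta}/j$ in
$L_2$, so the integral equals $-\Re\lambda$. If $|\lambda|>1$ we write
the logarithm as $\log|\lambda|+\log|1-\lambda^{-1}e^{-i\theta}|$, and
the integral equals $2\log|\lambda|-\Re\lambda^{-1}$. This proves
\eqref{riesz}, and $h$ is subharmonic because $1+\cos\theta\ge0$.
Finally, $\Re\lambda\le h(\lambda)+1$ when $|\lambda|\ge1$.
\end{proof}

Now suppose $T=K+W$, where $K$ has finite rank and $\|W\|\le\frac14$. We
introduce an analytic disk of finite rank operators and its determinant:
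\[
F(z)=zK(I-zW)^{-1},\qquad D(z)=\det(I-F(z)),\qquad |z|<4.
\]
Then $I-zT=(I-F(z))(I-zW)$. By the Weinstein--Aronszajn formula
\cite[Theorem IV.6.2]{Ka}, the zeros of $D$ are the numbers
$1/\lambda_n(T)$ with $|\lambda_n(T)|>\frac14$, and the order of each
zero is the algebraic multiplicity of the eigenvalue. Also $D(0)=1$ and
$D'(0)=-\tr K$. The next lemma is a form of the Poisson--Jensen formula.

\begin{lemma}\label{mean}
We have
\begin{align*}
\mu(2T)&=\int_0^{2\pi}\log|D(2e^{i\theta})|\frac{d\theta}{2\pi},\\
\hat h(T)&=\Re\tr K+
\int_0^{2\pi}\log|D(e^{i\theta})|\,(1+\cos\theta)\frac{d\theta}{\pi}.
\end{align*}
\end{lemma}

\begin{proof}
The first identity is Jensen's formula. For the second, write
\[
D(z)=e^{G(z)}\prod_{|\lambda_n|\ge1}(1-\lambda_nz),
\]
with $G$ analytic near the closed unit disk and $G(0)=0$. Differentiation
at the origin gives $G'(0)=\chi(T)-\tr K$. The factor $e^G$ contributes
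$\Re G'(0)$ to the integral. By \eqref{riesz}, the product contributes
$\hat h(T)-\Re\chi(T)$.
\end{proof}

The geometry of $X$ enters through a standard estimate of minors (cf.\
\cite{P2}, \cite{JS2}).

\begin{lemma}\label{det}
Suppose $y_1,\dots,y_m$ lie in a subspace $E$ of dimension at most $N$,
and $y_1^*,\dots,y_m^*\in X^*$. Then
\[
\Big|\det\Big(I-\sum_{i=1}^my_i^*\otimes y_i\Big)\Big|
\le\prod_{i=1}^m\big(1+d_N(X)\|y_i^*\|\|y_i\|\big).
\]
\end{lemma}

\begin{proof}
The determinant equals $\sum_S(-1)^{|S|}\det(y_i^*(y_j))_{i,j\in S}$,
where $S$ runs over the subsets of $\{1,\dots,m\}$. Choose a Hilbert norm
on $E$ with $\|y\|\le|y|\le d_N(X)\|y\|$. On $E$ the functional $y_i^*$
is represented by a vector $z_i$ with $|z_i|\le\|y_i^*\|$. The minor
indexed by $S$ is the inner product of $\bigwedge_{i\in S}y_i$ and
$\bigwedge_{i\in S}z_i$, so its modulus is at most
$\prod_{i\in S}|y_i||z_i|$. Now sum over $S$.
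\end{proof}

We can now give our substitute for Theorem 2.7 of \cite{K}.

\begin{theorem}\label{key}
Suppose $T$ is compact and $K=\sum_{i=1}^my_i^*\otimes y_i$, where the
$y_i$ span a space of dimension at most $N$. If $t>0$ and
$\|T-K\|\le t/4$, then
\[
\Big|\sum_{|\lambda_n(T)|\ge t}\lambda_n(T)-\tr K\Big|
\le4t\sum_{i=1}^m
\log\Big(1+\frac{4d_N(X)}{t}\|y_i^*\|\|y_i\|\Big).
\]
\end{theorem}

\begin{proof}
By homogeneity we may take $t=1$. Let $M$ be the sum of logarithms on the
right and put $W=T-K$. For $|z|\le2$ we have $\|z(I-zW)^{-1}\|\le4$, and
so $\log|D(z)|\le M$ by Lemma \ref{det}. Both measures in Lemma
\ref{mean} are positive, and their masses are $1$ and $2$. Hence
\[
\nu(T)\log2\le\mu(2T)\le M,\qquad \hat h(T)\le\Re\tr K+2M.
\]
Lemma \ref{sub} now gives
\[
\Re(\chi(T)-\tr K)\le(2+1/\log2)M\le4M.
\]
Multiplying $T$ and $K$ by a scalar of modulus one multiplies
$\chi(T)-\tr K$ by that scalar and does not change $M$. This completes
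the proof.
\end{proof}

\section{The main results}

Let us say that $X$ has \emph{slow distortion} if
$d_{\tau_k}(X)=O(k\log k)$. This is \eqref{rate} with $\alpha=1$. We
shall use the fact that the unit sphere of a complex normed space of
dimension $n$ has a $\frac12$-net with at most $25^n$ points.

\begin{lemma}\label{dual}
If $X$ has slow distortion, then so do $X^*$, $\ell_2(X)$, and all
subspaces and quotients of $X$.
\end{lemma}

\begin{proof}
Suppose $V\subset X^*$ has dimension at most $n$. For each $x^*$ in a
$\frac12$-net of its sphere pick $x\in B_X$ with $|x^*(x)|\ge\frac56$,
and let $E$ be the span of these vectors. Then
$\|x^*|_E\|\ge\frac13\|x^*\|$ for all $x^*\in V$. It follows that
$d_n(X^*)\le3d_{25^n}(X)$. Since $25^{\tau_k}\le\tau_{k+2}$ for $k\ge3$,
this settles the case of $X^*$.

Subspaces are trivial, and $X/Y$ embeds isometrically in $(Y^\perp)^*$.
Finally, a subspace of an $\ell_2$-sum is contained in the $\ell_2$-sum
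of its coordinate projections, so that
\begin{equation}\label{sum}
d_n\Big(\big(\textstyle\sum_kE_k\big)_{\ell_2}\Big)=\sup_kd_n(E_k)
\end{equation}
for any Banach spaces $E_k$.
\end{proof}

All martingales below are adapted to increasing sequences of finite
partitions. We need a martingale cotype inequality (cf.\ \cite{P1}) with
exponent exactly $2$, whose constant depends only slightly on the length.

\begin{lemma}\label{mart}
Suppose $X$ has slow distortion. There is a constant $C$ such that every
martingale $(f_j)_{j=0}^J$ with values in $B_X$, where $J\ge2$, satisfies
\[
\sum_{j=1}^J\E\|f_j-f_{j-1}\|^2\le C(\log^*J)^3.
\]
\end{lemma}

\begin{proof}
Let $(\mathcal P_j)$ be the partitions. Put $m=J^4$ and consider the
rooted tree of depth $J$ in which every node other than a leaf has $m$
children. It has at most $N=2m^J$ nodes. We label it at random. The root
receives an atom of $\mathcal P_0$, chosen according to its probability.
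If a node of depth $j-1$ has received the atom $A$, its children receive
atoms of $\mathcal P_j$, chosen independently according to their
conditional probabilities given $A$.

For a node $s$ of depth $j$, let $y_s$ be the value of $f_j$ on its atom.
If $s'$ has depth $j$ and parent $s$, then $(y_s,y_{s'})$ has the
distribution of $(f_{j-1},f_j)$. Put
$e_s=\frac1m\sum_{s'}y_{s'}-y_s$, the sum being over the children of $s$.
Given the atom of $s$, the $y_{s'}$ are independent with mean $y_s$.
Symmetrizing with random signs, and using the parallelogram law in the
span of the $y_{s'}$, we obtain
\begin{equation}\label{sym}
\E\|e_s\|\le\frac2m\,\E\Big\|\sum_{s'}\pm y_{s'}\Big\|
\le\frac{2d_m(X)}{\sqrt m}.
\end{equation}

Fix a labelling and let $d=d_N(X)$. On the span of all the $y_s$ choose a
Hilbert norm with $\|y\|\le|y|\le d\|y\|$. Then
\begin{align*}
\frac1m\sum_{s'}\|y_{s'}-y_s\|^2
&\le\frac1m\sum_{s'}|y_{s'}|^2-|y_s|^2-2\Re(e_s,y_s)\\
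&\le\frac1m\sum_{s'}|y_{s'}|^2-|y_s|^2+2d^2\|e_s\|.
\end{align*}
Average this over the nodes $s$ of depth $j-1$ and add over
$1\le j\le J$. The squared Hilbert norms telescope to at most $d^2$.
Taking expectations and using \eqref{sym}, we find
\[
\sum_{j=1}^J\E\|f_j-f_{j-1}\|^2
\le d_N(X)^2\Big(1+\frac{4d_m(X)}{J}\Big).
\]
By slow distortion $d_m(X)/J$ is bounded. For large $J$ we have
$N\le2^{2^J}$, so $\log^*N\le\log^*J+2$ and
$d_N(X)^2=O((\log^*J)^3)$.
\end{proof}

We write $\E_{\mathcal P}$ for conditional expectation with respect to a
partition $\mathcal P$, and $|\mathcal P|$ for the number of its atoms.

\begin{lemma}\label{reg}
Suppose $X$ has slow distortion. There exists $L_0$ with the following
property. If $f$ is a $B_X$-valued function on a countable probability
space, $\mathcal P$ is a finite partition and $L\ge L_0$ is an integer,
then $\mathcal P$ has a refinement $\mathcal Q$ such that
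$|\mathcal Q|\le2^L|\mathcal P|$ and
\begin{equation}\label{weak}
\E|x^*(f-\E_{\mathcal Q}f)|\le L^{-1/3}\qquad(x^*\in B_{X^*}).
\end{equation}
\end{lemma}

\begin{proof}
Start with $\mathcal Q=\mathcal P$. Suppose \eqref{weak} fails for some
$x^*$. After replacing $x^*$ by $ix^*$ if necessary, the function
$\xi=\Re x^*(f-\E_{\mathcal Q}f)$ satisfies $\E|\xi|>\frac12L^{-1/3}$.
Form $\mathcal Q'$ by dividing each atom into the parts where $\xi\ge0$
and $\xi<0$. Then $|\mathcal Q'|\le2|\mathcal Q|$ and
\[
\E\|\E_{\mathcal Q'}f-\E_{\mathcal Q}f\|
\ge\E|\E_{\mathcal Q'}\xi|=\E|\xi|>\tfrac12L^{-1/3}.
\]
Replace $\mathcal Q$ by $\mathcal Q'$ and repeat. If this could be done
$L$ times, Lemma \ref{mart} would give $\frac14L^{1/3}\le C(\log^*L)^3$,
which is false for large $L$.
\end{proof}

We come to the trace theorem. For a compact operator $T$ put
\[
t_k=\tau_{2k}^{-2},\qquad
\sigma_k(T)=\sum_{|\lambda_n(T)|\ge t_k}\lambda_n(T).
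\]

\begin{theorem}\label{main}
Suppose $X$ has slow distortion and $u\in X^*\hat\otimes X$. Then
\[
\lim_{J\to\infty}\frac1{\log\log J}
\sum_{k=2}^J\frac{|\sigma_k(T_u)-\tr u|}{k\log k}=0.
\]
\end{theorem}

\begin{proof}
We can write $u=\E(g\otimes f)$, where $\mathbb N$ carries a probability
measure with positive mass at every point, $f:\mathbb N\to B_X$, and
$g:\mathbb N\to X^*$ is bounded in norm by some $R>0$. Let $T=T_u$ and
$a_k=\tau_{2k}$. Thus $t_k=a_k^{-2}$ and $a_{k+1}=2^{2^{a_k}}$. Fix
$k_0\ge2$ so that for all $k\ge k_0$,
\[
a_k^7\ge L_0,\qquad 2^{a_k^7}(a_k+1)\le a_{k+1},\qquad
Ra_k^{-7/3}\le t_k/4.
\]

We construct increasing partitions $(\mathcal P_k)_{k\ge k_0}$ such that
$|\mathcal P_k|\le a_k$ and $\{1\},\dots,\{k\}$ are atoms of
$\mathcal P_k$. Let $\mathcal P_{k_0}$ consist of the first $k_0$
singletons and the rest of $\mathbb N$. Given $\mathcal P_k$, split off
the point $k+1$ and apply Lemma \ref{reg} with $L=a_k^7$ to obtain
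$\mathcal P_{k+1}$.

Put $f_k=\E_{\mathcal P_k}f$ and $g_k=\E_{\mathcal P_k}g$, and consider
the finite rank operators
\[
K_k=\E(g_k\otimes f_k)=\E(g\otimes f_k).
\]
Since $f_k=f$ and $g_k=g$ on $\{1,\dots,k\}$, we have
$\tr K_k\to\tr u$. For $x\in B_X$ and $x^*\in B_{X^*}$, \eqref{weak}
gives
\[
|x^*((T-K_{k+1})x)|\le R\,\E|x^*(f-f_{k+1})|\le t_k/4.
\]
Hence $\|T-K_{k+1}\|\le t_k/4$. By the martingale property,
\begin{equation}\label{split}
K_{k+1}=\E(g_k\otimes f_k)
+\E\big((g_{k+1}-g_k)\otimes(f_{k+1}-f_k)\big).
\end{equation}
The first term is a sum of at most $a_k$ elementary tensors, each of norm
at most $R$. The second is a finite sum of elementary tensors whose norms
add up to
\[
\delta_k=\E\big(\|g_{k+1}-g_k\|\,\|f_{k+1}-f_k\|\big).
\]
All the vectors of $X$ which occur lie in the span of the values of
$f_{k+1}$, and this has dimension at most $a_{k+1}$.

Let $\gamma_k=d_{a_{k+1}}(X)$, so that $\gamma_k=O(k\log k)$. We apply
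Theorem \ref{key} to the representation \eqref{split}, using
$\log(1+x)\le x$ for the tensors in the second term. This yields
\[
|\sigma_k(T)-\tr K_{k+1}|
\le\frac4{a_k}\log(1+4R\gamma_ka_k^2)+16\gamma_k\delta_k.
\]
The first term on the right tends to zero. So there are a constant $C$
and a sequence $\epsilon_k\to0$ with
\[
\frac{|\sigma_k(T)-\tr u|}{k\log k}
\le\frac{\epsilon_k}{k\log k}+C\delta_k\qquad(k\ge k_0).
\]
By Lemma \ref{dual} we may use Lemma \ref{mart} both for $(f_k)$ and for
$(g_k/R)$. The Cauchy--Schwarz inequality then gives
\[
\sum_{k=k_0}^J\delta_k=O\big((\log^*J)^3\big)=o(\log\log J).
\]
Since $\sum_{k=2}^J(k\log k)^{-1}\sim\log\log J$, the proof is complete.
\end{proof}

\begin{corollary}\label{lid}
Suppose $X$ has slow distortion. Then $X$ has the approximation property,
and every nuclear operator $T$ on $X$ satisfies
\[
\tr T=\lim_{J\to\infty}\frac1{\log\log J}
\sum_{k=2}^J\frac{\sigma_k(T)}{k\log k}.
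\]
If $\sum\lambda_n(T)$ converges, even conditionally, its sum is $\tr T$.
In particular $X$ is a Lidskii space.
\end{corollary}

\begin{proof}
If $T_u=0$, Theorem \ref{main} gives $\tr u=0$. Thus $X$ has the
approximation property, and the formula follows from the same theorem. If
the series converges, then $\sigma_k(T)$ tends to its sum.
\end{proof}

By Lemma \ref{dual} the same conclusions hold in every quotient of a
subspace of $\ell_2(X)$.

\section{The examples}

For $y\in c_0$ and $s\in\mathbb N$ we define
\[
q_s(y)=\max_{|A|\le s}\Big(\sum_{i\in A}|y_i|^2\Big)^{1/2}.
\]
Finite sequences are extended by zeros. Both of our examples are built
from these norms.

\begin{lemma}\label{net}
Suppose $V\subset c_0$ has dimension at most $r$ and $s\in\mathbb N$.
Then there is a Hilbert norm $p$ on $V$ with
$\frac12q_s\le p\le q_{25^rs}$.
\end{lemma}

\begin{proof}
Take a $\frac12$-net of at most $25^r$ points in the sphere of $(V,q_s)$.
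For each of its points choose a set at which the maximum defining $q_s$
is attained. Let $A$ be the union of these sets, and put
$p(y)=(\sum_{i\in A}|y_i|^2)^{1/2}$. The lower estimate follows from the
triangle inequality, and the upper one from $|A|\le25^rs$.
\end{proof}

Non-Hilbertian spaces with a symmetric basis and slowly growing $d_n$
appear in \cite{JS1}. We give a short construction, in order to show that
Corollary \ref{lid} reaches spaces not covered by \cite{P2} and
\cite{JS2}.

\begin{proposition}
There is a Lidskii space $Z$ with a symmetric basis such that
$G_n(Z)^{1/n}\to\infty$. Thus $Z$ is not a $\Gamma$-space, and in
particular it is not isomorphic to $\ell_2$.
\end{proposition}

\begin{proof}
Put $r_l=\tau_{2^l}$, $s_0=1$ and $s_{l+1}=25^{r_l}s_l$. Let $Z$ be the
completion of the finitely supported sequences under the norm
\[
\|y\|^2=\sum_{l\ge0}4^{-l}q_{s_l}(y)^2.
\]
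Suppose $V\subset Z$ has dimension at most $r_j$. For $l\ge j$, Lemma
\ref{net} gives Hilbert norms $p_l$ on $V$ with
$\frac12q_{s_l}\le p_l\le q_{s_{l+1}}$. Let
$p^2=\sum_{l\ge j}4^{-l}p_l^2$. As
$\sum_{l<j}4^{-l}q_{s_l}^2\le\frac43q_{s_j}^2$, we have
$2^{-j-2}\|y\|\le p(y)\le2\|y\|$ on $V$. Hence $d_{\tau_k}(Z)\le16k$ for
$k\ge1$, and $Z$ is a Lidskii space.

Let $\phi(n)$ be the norm of the sum of the first $n$ basis vectors. By
dominated convergence, $\phi(n)^2/n\to0$. Apply the coordinate
functionals to the unit vectors $\phi(n)^{-1}(e^{2\pi ijk/n})_{k\le n}$,
$1\le j\le n$. This gives $G_n(Z)^{1/n}\ge\sqrt n/\phi(n)$.
\end{proof}

The next construction rests on the fact that Euclidean space contains
exponentially many almost orthogonal vectors. This allows each step of
Enflo's scheme to climb one level of the tower.

\begin{theorem}\label{example}
Suppose $2\le w_1\le w_2\le\cdots$ and $\sum1/w_k<\infty$. Then there is
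an $\ell_2$-sum $Y$ of finite-dimensional spaces such that:
\begin{enumerate}
\item $d_{\tau_k}(Y)\le4w_k$ for all $k\ge1$.
\item $Y$ has a closed subspace without the approximation property.
\item There is a nuclear operator $T$ on $Y$ with $T^2=0$ and $\tr T=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k\ge1$ put
\[
m_k=\tau_{k+3},\qquad n_k=m_k^4,\qquad b_k=25^{\tau_k},\qquad
L_k=\min(k,\lfloor\log_2w_k\rfloor).
\]
Then $L_k\ge1$ and $\sum2^{-L_k}<\infty$. Since $5k\tau_k\le\tau_{k+2}$,
we also have $b_k^{L_k}\le m_k$. Let $H_k=\ell_2^{n_k}$, with norm
$|\cdot|$ and standard basis $(e_{k,i})$. We regard the $H_k$ as mutually
orthogonal.

We first choose vectors $v_{k,i}\in H_k$, $1\le i\le n_{k+1}$. They are
to have all coordinates equal to $\pm m_k^{-2}$, to form a union of
$n_{k+1}/n_k$ orthonormal bases, and to satisfy
\begin{equation}\label{orth}
|(v_{k,i},v_{k,j})|\le1/m_k\qquad(i\ne j).
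\end{equation}
To produce each basis, multiply the coordinates of the normalized Walsh
basis by a fresh sequence of independent random signs. The inner product
of two vectors from different bases is then an average of $m_k^4$
independent signs. By Hoeffding's inequality it violates \eqref{orth}
with probability at most $2e^{-m_k^2/2}$. There are fewer than
$\frac12n_{k+1}^2=\frac122^{8m_k}$ pairs, and $2^{8m_k}e^{-m_k^2/2}<1$.
So a suitable choice exists.

In $E_k=H_k\oplus H_{k+1}$ consider the vectors
\[
x_{k,i}=v_{k,i}+e_{k+1,i},\qquad z_{k,i}=v_{k,i}-e_{k+1,i}
\qquad(1\le i\le n_{k+1}).
\]
For $y\in E_k$ let $\Phi_ky$ be the sequence $((y,z_{k,i}))_i$. By
\eqref{orth}, the Gram matrix of any $m_k$ of the $z_{k,i}$ has norm at
most $3$. Therefore
\begin{equation}\label{bessel}
q_s(\Phi_ky)^2\le3|y|^2\qquad(s\le m_k).
\end{equation}
Writing $b=b_k$ and $L=L_k$, we give $E_k$ the norm
\[
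\|y\|_k^2=|y|^2+\sum_{l=1}^{L}4^l\,q_{b^{L-l}}(\Phi_ky)^2.
\]
It has the following properties.
\begin{itemize}
\item[(a)] $|y|\le\|y\|_k\le2^{L_k+1}|y|$.
\item[(b)] $|(y,z_{k,i})|\le2^{-L_k}\|y\|_k$ for all $i$.
\item[(c)] If $|(y,z_{k,i})|\le1/m_k$ for all $i$, then
$\|y\|_k^2\le|y|^2+1$.
\item[(d)] $d_{\tau_k}(E_k)\le8$.
\end{itemize}
Indeed, (a) follows from \eqref{bessel}, and (b) from the term $l=L$. For
(c), note that $\sum_{l=1}^L4^lb^{L-l}\le b^L\le m_k$. To prove (d), let
$V\subset E_k$ have dimension at most $\tau_k$. Lemma \ref{net} gives
Hilbert norms $p_l$ on $\Phi_kV$ with
$\frac12q_{b^{L-l}}\le p_l\le q_{b^{L-l+1}}$. The Hilbert norm on $V$
defined by $p(y)^2=|y|^2+\sum_{l=1}^L4^lp_l(\Phi_ky)^2$ then satisfies
\[
\tfrac14\|y\|_k^2\le p(y)^2
\le|y|^2+4q_{b^L}(\Phi_ky)^2+4(\|y\|_k^2-|y|^2)\le13\|y\|_k^2,
\]
where we used \eqref{bessel} in the last step. As $2\sqrt{13}<8$, this
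proves (d).

Let $Y=(\sum E_j)_{\ell_2}$. For $j\ge k$ we have $d_{\tau_k}(E_j)\le8$
by (d). For $j<k$ we have $d_{\tau_k}(E_j)\le2w_k$ by (a). So (1) follows
from \eqref{sum}.

Let $X$ be the closed subspace of $Y$ consisting of all its elements of
the form $(h_k+h_{k+1})_{k\ge1}$ with $h_k\in H_k$. We identify such an
element with the sequence $(h_k)$, so that
\[
\|(h_k)\|_X^2=\sum_k\|h_k+h_{k+1}\|_k^2.
\]
Each $H_k$ is now a subspace of $X$. By (a), a vector $y\in H_k$
satisfies $\|y\|_X\le2^{k+2}|y|$, and the functional $(\cdot,y)$ has norm
at most $|y|$ on $X$. By (b), the functional $(\cdot,z_{k,i})$ has norm
at most $2^{-L_k}$ on $X$.

We claim that $\|x_{k,i}\|_X\le3$. The nonzero components of this vector
in $Y$ are $v_{k,i}\in E_{k-1}$ (absent if $k=1$), $x_{k,i}\in E_k$ and
$e_{k+1,i}\in E_{k+1}$. For every $j$,
\begin{gather*}
|(v_{k,i},z_{k-1,j})|=m_k^{-2},\qquad
|(e_{k+1,i},z_{k+1,j})|=m_{k+1}^{-2},\\
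|(x_{k,i},z_{k,j})|=|(v_{k,i},v_{k,j})-\delta_{ij}|\le m_k^{-1}.
\end{gather*}
Thus (c) applies to all three components, and
$\|x_{k,i}\|_X^2\le2+3+2$. This proves the claim.

For vectors $y,y'$ with real coordinates we write $y\otimes y'$ for the
tensor $(\cdot,y)\otimes y'\in X^*\otimes X$. Put
\[
u_k=\frac1{n_k}\sum_{j=1}^{n_k}e_{k,j}\otimes e_{k,j}
=\frac1{n_{k+1}}\sum_{i=1}^{n_{k+1}}v_{k,i}\otimes v_{k,i}.
\]
The two expressions agree because the $v_{k,i}$ form a union of
orthonormal bases. Expanding, we get
\[
\frac1{n_{k+1}}\sum_iz_{k,i}\otimes x_{k,i}
=u_k-u_{k+1}+\frac1{n_{k+1}}\sum_{j=1}^{n_k}
(e_{k,j}\otimes y_{k,j}-y_{k,j}\otimes e_{k,j}),
\]
where $y_{k,j}=\sum_i(v_{k,i},e_{k,j})e_{k+1,i}$ has Euclidean norm
$(n_{k+1}/n_k)^{1/2}$. Consequently, in the projective norm,
\[
\|u_k-u_{k+1}\|\le3\cdot2^{-L_k}+2^{k+4}(n_k/n_{k+1})^{1/2}.
\]
The right side is summable, so $u_k$ converges to some
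$u\in X^*\hat\otimes X$. Since $\tr u_k=1$ for every $k$, we have
$\tr u=1$. On the other hand $\|T_{u_k}\|\le2^{k+2}/n_k\to0$, so $T_u=0$.
This proves (2).

Finally, write $u=\sum x_i^*\otimes x_i$ with
$\sum\|x_i^*\|\|x_i\|<\infty$, and extend each $x_i^*$ to $Y$ with the
same norm. The resulting nuclear operator $T$ maps $Y$ into $X$ and
vanishes on $X$, so $T^2=0$. As $Y$ has the approximation property,
$\tr T$ is well defined, and it equals $\sum x_i^*(x_i)=1$.
\end{proof}

The choice $w_k=2k^{1+\epsilon}$ gives the example mentioned in the
abstract, which certainly satisfies $d_n(X)=o(\log n)$. We end by putting
the two halves of the paper together.

\begin{theorem}\label{final}
For a real number $\alpha$ the following are equivalent:
\begin{enumerate}
\item $\alpha\le1$.
\item Every complex Banach space satisfying \eqref{rate} is a Lidskii
space.
\item Every complex Banach space satisfying \eqref{rate} has the
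approximation property.
\end{enumerate}
\end{theorem}

\begin{proof}
Corollary \ref{lid} shows that (1) implies (2). The case $T_u=0$ of
\eqref{trace} shows that (2) implies (3). If $\alpha>1$, apply Theorem
\ref{example} with $w_k=2+k(\log k)^\alpha$. The subspace obtained there
satisfies \eqref{rate} and fails the approximation property. Hence (3)
implies (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{D} A.M. Davie, \emph{The approximation problem for Banach
spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{E} P. Enflo, \emph{A counterexample to the approximation problem
in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to
matrices and applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{G} A. Grothendieck, \emph{Produits tensoriels topologiques et
espaces nucl\'eaires}, Mem. Amer. Math. Soc. \textbf{16} (1955).

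\bibitem{J} W.B. Johnson, \emph{Banach spaces all of whose subspaces have
the approximation property}, Special topics of applied mathematics,
North-Holland, Amsterdam, 1980, 15--26.

\bibitem{JKMR} W.B. Johnson, H. K\"onig, B. Maurey and J.R. Retherford,
\emph{Eigenvalues of $p$-summing and $\ell_p$-type operators in Banach
spaces}, J. Funct. Anal. \textbf{32} (1979), 353--380.

\bibitem{JS1} W.B. Johnson and A. Szankowski, \emph{Hereditary
approximation property}, Ann. of Math. \textbf{176} (2012), 1987--2001.

\bibitem{JS2} W.B. Johnson and A. Szankowski, \emph{The trace formula in
Banach spaces}, Israel J. Math. \textbf{203} (2014), 389--404.

\bibitem{K} N.J. Kalton, \emph{Spectral characterization of sums of
commutators I}, J. Reine Angew. Math. \textbf{504} (1998), 115--125.

\bibitem{Ka} T. Kato, \emph{Perturbation theory for linear operators},
2nd ed., Springer, Berlin, 1976.

\bibitem{L} V.B. Lidskii, \emph{Non-selfadjoint operators with a trace},
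Dokl. Akad. Nauk SSSR \textbf{125} (1959), 485--487.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{The uniform
approximation property in Orlicz spaces}, Israel J. Math. \textbf{23}
(1976), 142--155.

\bibitem{P1} G. Pisier, \emph{Martingales with values in uniformly convex
spaces}, Israel J. Math. \textbf{20} (1975), 326--350.

\bibitem{P2} G. Pisier, \emph{Weak Hilbert spaces}, Proc. London Math.
Soc. \textbf{56} (1988), 547--579.

\bibitem{S} A. Szankowski, \emph{Subspaces without the approximation
property}, Israel J. Math. \textbf{30} (1978), 123--129.

\end{thebibliography}

\end{document}
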